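\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Sp}{{\mathbb S}^{d-1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ii}{{\sf i}}
\newcommand{\ee}{{\sf e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bidomain Fronts Beyond Singularities]
{Bidomain Fronts and Anisotropic\\ Mean Curvature Flow Beyond Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp interface limit of the bidomain equations with the balanced FitzHugh-Nagumo cubic is determined. In every dimension, and for smoothly varying conductivity tensors with convex Frank diagram, the fronts converge for all times to the level set solution of an anisotropic mean curvature flow. The tensors need not be close to proportional, and neither regularity of the limit nor convergence of energies is assumed. Convexity cannot be omitted. The same limit is obtained directly from the microscopic problem, when the cell size is at most a fixed power of the front width. The missing maximum principle is replaced by an inequality of Modica type, valid for every pair of tensors. It rests on a sharp integral inequality on the line, in which the hyperbolic tangent gives equality.
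\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the motion of thin fronts in the bidomain description of cardiac tissue, for which \cite{CPS14} is a general reference. We begin at the level of cells. Let $\TT=\RR^d/\mathbb Z^d$ be divided by a membrane $\Sigma_\eta$ of period $\eta$ into an intra-cellular part $\Omega_\ii^\eta$ and an extra-cellular part $\Omega_\ee^\eta$. The microscopic problem reads
\begin{equation}\label{micro}
\begin{aligned}
\dv({\sf a}(x/\eta)\nabla u)&=0 &&\text{in }\TT\setminus\Sigma_\eta,\\
u_\ii-u_\ee=v,\quad [\![\nu\cdot{\sf a}(x/\eta)\nabla u]\!]&=0 &&\text{on }\Sigma_\eta,\\
\partial_tv+|\Sigma_\eta|\,\nu\cdot{\sf a}(x/\eta)\nabla u+\ve^{-2}W'(v)&=0 &&\text{on }\Sigma_\eta.
\end{aligned}
\end{equation}
Here $u_\ii,u_\ee$ are the restrictions of the potential $u$ to the two phases, ${\sf a}$ is the conductivity, $\nu$ points out of $\Omega^\eta_\ii$, and the area $|\Sigma_\eta|$ fixes the time scale. The ionic current is given by
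$$W(v)=\tfrac12(1-v^2)^2,\qquad W'(v)=2(v^3-v).$$
Up to an affine change of $v$, this is the FitzHugh-Nagumo cubic with threshold $1/2$, the slow gating variable being set to zero. The parameter $\ve\in(0,1]$ measures the width of a front.

Global solvability of the microscopic problem was established by Colli Franzone and Savar\'e \cite{CS02}, and its theory in critical $L_p$-$L_q$-spaces is due to Simonett and Pr\"uss \cite{SP18}, who also treat the constant equilibria. As $\eta\to0$ one arrives, see \cite{PSC05}, at the macroscopic system
$$\partial_tv+\ve^{-2}W'(v)=\dv(A_\ii\nabla u_\ii)=-\dv(A_\ee\nabla u_\ee),\qquad v=u_\ii-u_\ee .$$
We allow $d\ge2$ and arbitrary smooth, symmetric, positive definite tensors $A_\ii(x)$, $A_\ee(x)$, so that the fibers may rotate. Elimination of $u_\ii,u_\ee$ gives the evolution equation
\begin{equation}\label{macro}
\partial_tv+\cA v+\ve^{-2}W'(v)=0\quad\text{in }(0,\infty)\times\TT,
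\end{equation}
where the bidomain operator $\cA$ has the principal symbol
$$Q(x,k)=\frac{q_\ii q_\ee}{q_\ii+q_\ee},\qquad q_j=k\cdot A_j(x)k .$$
Put $\varphi=\sqrt Q$. The set $\{k:\varphi(x,k)\le1\}$ is called the {\em Frank diagram}.

The formal expansions behind the eikonal-curvature models of electrocardiology \cite{CGR90,Ke91,BCP97} predict that, as $\ve\to0$, a front with unit normal $\nu$ moves with normal velocity
\begin{equation}\label{law}
V_\nu=-\varphi(x,\nu)\,\dv\big[\nabla_k\varphi(x,\nu)\big].
\end{equation}
For $\cA=-\Delta$ this was proved for all times, in the level set sense, by Evans, Soner and Souganidis \cite{ESS92}. A measure theoretic approach was developed by Ilmanen \cite{Il93} and Soner \cite{So97}. Both methods depend on the maximum principle. The first uses it for comparison, and the second to obtain a version of Modica's inequality $\ve^2|\nabla v|^2\le2W(v)$, see \cite{Mo85}. The operator $\cA$, however, is in general nonlocal and has no maximum principle. Ambrosio, Colli Franzone and Savar\'e \cite{ACS00} obtained the $\Gamma$-limit of the energy of \eqref{macro}. The Frank diagram may be nonconvex, and then planar fronts become unstable and wrinkle; see Mori and Matano \cite{MM16} and the computations in \cite{BPP13,MMNS22}. For non-proportional tensors, the published derivations of \eqref{law} known to us are formal.

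We prove the theorem of Evans, Soner and Souganidis for \eqref{macro} under the sole condition
\begin{equation}\tag{C}
\varphi(x,\cdot)\ \text{ is convex for each }x\in\TT .
\end{equation}
That is, if $U$ is the level set solution of \eqref{law}, then $v\to\pm1$ on $\{\pm U>0\}$, for all times and through all singularities. Condition (C) says precisely that \eqref{law} is degenerate parabolic. For example, it holds for $A_\ii={\rm diag}(\rho,1)$, $A_\ee={\rm diag}(1,\rho)$ if and only if $1/3\le\rho\le3$. Whenever constant tensors violate (C), we show that convergence fails even for some smooth solutions of \eqref{law}. For $d=3$ and $\eta\le\ve^N$ we also pass from \eqref{micro} to \eqref{law} in a single limit.

The main new point is that Modica's inequality survives in an averaged, directional form. If a vector $p$ satisfies $(p\cdot k)^2<Q(x,k)$, then $\cA$ dominates $-(p\cdot\nabla)^2$ as a quadratic form, up to lower order terms. This property is of no use with nonlinear test functions, but it does apply to the differences $v(x+\ve hp)-v(x)$. We integrate the resulting energy estimates against $dh/\sinh^2h$. By an algebraic property of the cubic, the outcome controls $\ve^2(p\cdot\nabla v)^2-2W(v)$, with exactly the constant needed for a barrier argument.

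Section 2 collects the properties of $\cA$ and of the level set equation. The inequality on the line is derived in Section 3. In Section 4 it is turned into the inequality of Modica type, and the energy balance is localized. Section 5 contains the convergence theorem, its extension to unprepared data, and the necessity of (C). The microscopic problem is treated in Section 6.

\section{The Linear Operator and the Limit Flow}
We write $H^s=H^s_2(\TT)$, and $|\cdot|_r$ and $(\cdot|\cdot)$ for the norm of $L_r(\TT)$ and the inner product of $L_2(\TT)$. Constants $c,C>0$ never depend on $\ve$ or $\eta$.

\subsection{The Bidomain Operator}
With $\cA_j=-\dv(A_j\nabla\cdot)$ we have $\cA=\cA_\ii(\cA_\ii+\cA_\ee)^{-1}\cA_\ee$, the inverse acting on functions of mean zero. So $\cA$ is a self-adjoint classical pseudodifferential operator of order 2 with principal symbol $Q$, and
\begin{equation}\label{form}
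(\cA v|v)=\min\Big\{\sum_{j=\ii,\ee}\int_\TT A_j\nabla u_j\cdot\nabla u_j\,dx:\ u_\ii-u_\ee=v\Big\}.
\end{equation}
The minimizers satisfy $\cA v=\cA_\ii u_\ii=-\cA_\ee u_\ee$. Let $\cA^y$ be the operator belonging to the tensors $A_j(\cdot+y)$. From \eqref{form} and polarization we get
\begin{equation}\label{shift}
c|\nabla v|_2^2\le(\cA v|v)\le C|\nabla v|_2^2,\qquad |(\cA^y-\cA)v|_{H^{-1}}\le C|y|\,|\nabla v|_2 .
\end{equation}
Recall that the commutator of operators with principal symbols $p_1,p_2$ has principal symbol $-i\{p_1,p_2\}$, where $\{p_1,p_2\}=\nabla_kp_1\cdot\nabla_xp_2-\nabla_xp_1\cdot\nabla_kp_2$.

For $\zeta\in C^\infty(\TT)$ the operator $[[\cA,\zeta],\zeta]$ has order 0, hence $(\cA w|\zeta^2w)=(\cA(\zeta w)|\zeta w)+O(|w|_2^2)$. Similarly $|\zeta\,p\cdot\nabla w|_2^2=|p\cdot\nabla(\zeta w)|_2^2+O(|w|_2^2)$ for $p\in\RR^d$. Therefore, if
\begin{equation}\label{adm-p}
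(p\cdot k)^2<Q(x,k)\quad\text{for all }x\in\supp\zeta,\ k\in\Sp,
\end{equation}
then G\aa rding's inequality for $\cA+(p\cdot\nabla)^2$ yields
\begin{equation}\label{gar}
(\cA w|\zeta^2w)\ge|\zeta\,p\cdot\nabla w|_2^2+c|\zeta w|^2_{H^1}-C|w|_2^2,\qquad w\in H^1 .
\end{equation}

For initial values in $H^1\cap L_4$, equation \eqref{macro} has a unique global solution, and for each $T>0$
\begin{equation}\label{class}
v\in H^1((0,T);L_2)\cap L_2((0,T);H^2)\cap L_6((0,T)\times\TT).
\end{equation}
Indeed, the first two bounds follow by testing the Fourier-Galerkin approximations with $\partial_tv$ and $-\Delta v$, since $(v^3|-\Delta v)\ge0$. The equation then gives $v^3\in L_2((0,T)\times\TT)$, and uniqueness follows from $W''\ge-2$.

\subsection{Convexity}
Set $F(x,k)=\frac12\nabla_kQ(x,k)$ and $F(x,0)=0$. Under (C) we have $\nabla_k\varphi(x,k)\cdot q\le\varphi(x,q)$, and as $\varphi$ is even,
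\begin{equation}\label{CS}
(F(x,k)\cdot q)^2\le Q(x,k)\,Q(x,q),\qquad k,q\in\RR^d .
\end{equation}
{\em This inequality is strict if $k$ and $q$ are linearly independent.} Otherwise, after normalizing $k$ and $\pm q$, we would have $Q(x,\cdot)=1$ on the segment between them. Being rational, $Q(x,\cdot)$ would equal 1 on a whole line, contradicting $Q\ge c|k|^2$.

\subsection{The Level Set Equation}
Assume (C). The level set form of \eqref{law} is
\begin{equation}\label{LS}
\partial_tU=\cL U:=\varphi(x,\nabla U)\dv\big[\nabla_k\varphi(x,\nabla U)\big],\qquad U(0)=U_0 .
\end{equation}
Note that $\cL(-U)=-\cL U$. A bounded upper semicontinuous function $U$ is a {\em subsolution} if, whenever $\phi$ is smooth and $U-\phi$ has a local maximum at a point with $t>0$, we have at this point
$$\partial_t\phi\le\cL\phi\ \text{ in case }\nabla\phi\ne0,\qquad
\partial_t\phi\le0\ \text{ in case }\nabla\phi=0,\ \nabla^2\phi=0 .$$
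It is a {\em solution} if $U$ and $-U$ are subsolutions. This is equivalent to the usual notion of viscosity solution, see \cite{BG95} and \cite[Chapter 2]{Gi06}.

We have $\cL U={\rm tr}(M(x,\nabla U)\nabla^2U)+m(x,\nabla U)$, where $M=\varphi\nabla^2_k\varphi\ge0$ and $m$ are smooth for $k\ne0$ and homogeneous of degrees 0 and 1. As the square root of a smooth nonnegative matrix, $M^{1/2}$ is Lipschitz in $x$, uniformly in $k$. For such geometric equations the following is known from \cite{GGIS91,BSS93}; see also \cite[Chapters 3 and 4]{Gi06}. {\em For each $U_0\in C(\TT)$ there is a unique solution $U\in C([0,\infty)\times\TT)$ of \eqref{LS}, and each subsolution on $[0,T)\times\TT$ which lies below $U_0$ at $t=0$ lies below $U$.}

\section{An Inequality on the Line}
Let $u\in C^\infty(\RR)$ be bounded together with its derivatives. For $h\in\RR$ we abbreviate
$$a=u(h),\quad b=u(0),\quad \delta=a-b,\quad z=\delta\coth h,\quad \alpha=u'(h)-z,\quad \beta=u'(0)-z,$$
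and $K(h)=\sinh^{-2}h$. The function $z$ is smooth, and $\alpha,\beta,\delta$ are bounded and $O(h)$, so all integrals below converge absolutely. Define
\begin{equation}\label{nZ}
n=(\alpha-\beta)^2+(W'(a)-W'(b))\delta,\qquad Z=\alpha^2-\beta^2+\tfrac12(a^2-b^2)\delta^2 .
\end{equation}
The quantity $n$ will appear in the energy estimate for differences, while $Z$ changes sign when the points $0$ and $h$ are interchanged.

\subsection{An Identity}
We introduce the functional
$$I(u)=\int_\RR K\Big[\tfrac32\alpha^2-\tfrac32\delta^2+\big(\tfrac32a^2+ab+\tfrac12b^2\big)\delta^2\Big]\,dh .$$
Since $W'(a)-W'(b)=2(a^2+ab+b^2-1)\delta$, we have
$$\int_\RR K\big(\tfrac12n+Z\big)\,dh-I(u)=\int_\RR K\big(\tfrac12\delta^2-\alpha\beta-\tfrac12\beta^2\big)\,dh .$$
Substitute $\tau=\tanh h$ and denote $d/d\tau$ by a dot. Then
\begin{equation}\label{subst}
K\,dh=\tau^{-2}d\tau,\qquad\delta=\tau z,\qquad\alpha=\tau\big[(1-\tau^2)\dot z-\tau z\big],\qquad\dot\beta=-\dot z .
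\end{equation}
Using $\beta+z=u'(0)$, we find
$$\tau^{-2}\big(\tfrac12\delta^2-\alpha\beta-\tfrac12\beta^2\big)=\frac{d}{d\tau}\Big[\frac{1-\tau^2}{2\tau}\beta^2+\frac\tau2u'(0)^2\Big].$$
The bracket on the right is smooth at $\tau=0$. Integration over $(-1,1)$ gives
\begin{equation}\label{ident}
u'(0)^2+I(u)=\int_\RR K\big(\tfrac12n+Z\big)\,dh .
\end{equation}

\subsection{A Calibration}
Put $S=1-b^2$. We are going to show that
\begin{equation}\label{lower}
I(u)\ge-S^2=-2W(b).
\end{equation}
Insert \eqref{subst} and $a=b+\tau z$ into $I$, and integrate the term $-2\tau(1-\tau^2)z\dot z$ by parts. This leads to
$$\tfrac23I(u)=\int_{-1}^1\big[(1-\tau^2)^2\dot z^2+V(\tau,z)\big]\,d\tau,\qquad
V=\tau^2z^4+\tfrac83b\tau z^3+2(b^2-\tau^2)z^2 .$$
Suppose first that $|b|\le1$. For $z\ge0$ let
$$\Theta=(1+b\tau)z-S,\qquad R(\tau,z)=\tau z^2+(b-\tau)z-\tfrac b3\Theta,$$
and for $z<0$ let $R(\tau,z)=R(-\tau,-z)$. As $R(\tau,0)=bS/3$ does not depend on $\tau$, the function $R$ is continuous, and
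$$\Psi(\tau,z)=2(1-\tau^2)\int_0^zR(\tau,\sigma)\,d\sigma$$
is of class $C^1$. With $\gamma=\frac13-\frac{b^2}9>0$ we have the polynomial identity
\begin{equation}\label{calib}
V+\partial_\tau\Psi-R^2+\tfrac13S^2=\Theta^2\big(\tfrac23z+\gamma\big),\qquad z\ge0 .
\end{equation}
To check it, note that for $z\ge0$
\begin{align*}
R&=\tau z^2+\big[\tfrac23b-(1+\tfrac13b^2)\tau\big]z+\tfrac13bS,\\
\partial_\tau\Psi&=(\tfrac23-2\tau^2)z^3+\big[(1+\tfrac13b^2)(3\tau^2-1)-\tfrac43b\tau\big]z^2-\tfrac43bS\tau z .
\end{align*}
Both sides of \eqref{calib} are then found to equal
$$\tfrac23(1+b\tau)^2z^3+\big[\tfrac{11}9b^2-1+(\tfrac{10}9b^3-\tfrac23b)\tau+\gamma b^2\tau^2\big]z^2-\big[\tfrac49b^2+2\gamma b\tau\big]Sz+\gamma S^2 .$$
The left side of \eqref{calib} is invariant under $(\tau,z)\mapsto(-\tau,-z)$, so it is nonnegative for all real $z$. Consequently, along $z=z(\tau)$,
$$(1-\tau^2)^2\dot z^2+V\ge-2(1-\tau^2)R\dot z-R^2+V\ge-\frac d{d\tau}\Psi(\tau,z(\tau))-\tfrac13S^2 .$$
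Since $z$ is bounded and $\Psi(\pm1,\cdot)=0$, integration proves \eqref{lower} for $|b|\le1$.

Now let $|b|>1$. The functional $I$ is the sum of a quadratic and a quartic part, and the latter is nonnegative. By the case $b=1$ we obtain $I(u)\ge b^2I(u/b)\ge0$. Thus \eqref{lower} always holds.

For $u=\tanh(\cdot+s)$ we have $z=S/(1+b\tau)$, hence $\Theta=0$ and $(1-\tau^2)\dot z+R=0$, and no loss occurs above. Together with \eqref{ident}, this proves the inequality on which the paper is based.

\begin{thm}\label{line}
Let $u\in C^\infty(\RR)$ be bounded together with its derivatives, and let $n,Z$ be given by \eqref{nZ}. Then
$$u'(0)^2-2W(u(0))\le\int_\RR\frac{\frac12n(h)+Z(h)}{\sinh^2h}\,dh .$$
Equality holds for $u=\pm\tanh(\cdot+s)$, $s\in\RR$.
\end{thm}
\noindent
Neither monotonicity of $u$ nor the bound $|u|\le1$ is required. This matters, as \eqref{macro} does not provide them.

\section{Energy Estimates}
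Condition (C) is not used in this section.

\subsection{The Discrepancy}
Fix $\zeta$ and $p$ subject to \eqref{adm-p}. Let $v\in C^\infty(\TT)$ and put
$$f=\cA v+\ve^{-2}W'(v),\qquad\Lambda=|\nabla v|_2^2+|f|_2^2 .$$
For $y\in\RR^d$, the difference $w=v(\cdot+y)-v$ solves
$$\cA w+\ve^{-2}\big(W'(v+w)-W'(v)\big)=g:=f(\cdot+y)-f+(\cA-\cA^y)v(\cdot+y).$$
By \eqref{shift} we have $|w|_2^2+|g|^2_{H^{-1}}\le C|y|^2\Lambda$. Testing with $\zeta^2w$, and using \eqref{gar} and Young's inequality, we get
\begin{equation}\label{diff}
c|\zeta w|_{H^1}^2+\int_\TT\zeta^2\Big[(p\cdot\nabla w)^2+\ve^{-2}\big(W'(v+w)-W'(v)\big)w\Big]dx\le C|y|^2\Lambda .
\end{equation}

For each $x\in\TT$ we apply Theorem \ref{line} to $u(s)=v(x+\ve sp)$. The quantities of Section 3 become functions of $(x,h)$. With $y=\ve hp$ we have $\delta=w$ and $\alpha-\beta=\ve p\cdot\nabla w$, so \eqref{diff} implies
\begin{equation}\label{n-est}
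\int_\TT\zeta^2n\,dx\le C\ve^4h^2\Lambda .
\end{equation}
To estimate $Z$ we use \eqref{diff} once more, with the same $y$ but with $(\zeta,p)$ replaced by $(1,0)$. As $(W'(a)-W'(b))\delta\ge(a^2+b^2-2)\delta^2$, this gives
$$\int_\TT\big[(\alpha-\beta)^2+(a^2+b^2)\delta^2\big]dx\le C\ve^2h^2\Lambda .$$
Moreover, $|\alpha+\beta|_2\le C\ve(1+|h|)|\nabla v|_2$. It follows that $\int_\TT|Z|\,dx\le C\ve^2(|h|+h^2)\Lambda$. The antisymmetry $Z(x+\ve hp,-h)=-Z(x,h)$ now gains a factor $\ve|h|$, namely
\begin{equation}\label{Z-est}
\int_\RR\int_\TT K\zeta^2Z\,dx\,dh=\frac12\int_\RR\int_\TT K\big[\zeta^2(x)-\zeta^2(x+\ve hp)\big]Z\,dx\,dh\le C\ve^3\Lambda .
\end{equation}
We multiply the inequality of Theorem \ref{line} by $\zeta^2/\ve$, integrate over $\TT$, and insert \eqref{n-est} and \eqref{Z-est}. Both sides of the resulting estimate are continuous on $H^2\cap L_6$, where smooth functions are dense. We have therefore proved an inequality of Modica type.

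\begin{thm}\label{modica}
Let $A_\ii,A_\ee$ be smooth, symmetric and positive definite, and let $\zeta\in C^\infty(\TT)$ and $p\in\RR^d$ satisfy \eqref{adm-p}. Then there is a constant $C$ such that
$$\int_\TT\zeta^2\Big[\ve(p\cdot\nabla v)^2-\frac2\ve W(v)\Big]dx\le C\ve^2\Big(|\nabla v|_2^2+|\cA v+\ve^{-2}W'(v)|_2^2\Big)$$
for all $\ve\in(0,1]$ and $v\in H^2\cap L_6$.
\end{thm}

\subsection{The Limit Measures}
Let $U_0\in C(\TT)$, $\Gamma_0=\{U_0=0\}$, and $e_\ve(v)=\ve|\nabla v|^2+\ve^{-1}W(v)$. Initial values $v^0_\ve$ are called {\em admissible for $U_0$} if, as $\ve\to0$,
\begin{equation}\label{adm}
\int_\TT e_\ve(v_\ve^0)\,dx\le C,\qquad\int_\TT U_0^2\big[e_\ve(v^0_\ve)+|v^0_\ve-\sgn U_0|^2\big]dx\to0 .
\end{equation}
No particular profile is prescribed. If $U_0$ is smooth with regular value 0, then $\tanh(U_0/\ve)$ is admissible.

With a view to Section 6 we allow for a residual. Fix $T>0$, and let $v=v_\ve$ belong to the class \eqref{class}, have admissible initial values, and satisfy
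\begin{equation}\label{res}
\partial_tv+\cA v+\ve^{-2}W'(v)=r_\ve,\qquad\ve\int_0^T|r_\ve|_2^2\,dt\to0 .
\end{equation}
The energy $E_\ve(v)=\frac\ve2(\cA v|v)+\frac1\ve\int_\TT W(v)\,dx$ has the time derivative $-\ve|\partial_tv|_2^2+\ve(r_\ve|\partial_tv)$. Hence
\begin{equation}\label{enbd}
\sup_{t\le T}\int_\TT e_\ve(v)\,dx+\ve\int_0^T|\partial_tv|_2^2\,dt\le C .
\end{equation}
In particular, $\sqrt\ve\,v$ is bounded in $L_\infty((0,T);H^1)$ and tends to 0 in $L_\infty((0,T);L_2)$. Along a subsequence it has a microlocal defect measure in the sense of G\'erard \cite{Ge91} and Tartar \cite{Ta90}. This is a finite measure $\mu\ge0$ on $[0,T]\times\TT\times\Sp$ such that
\begin{equation}\label{mdm}
\ve\int_0^T(P(t)v|v)\,dt\to\int\sigma_P\,d\mu
\end{equation}
for every smooth family $P(t)$ of classical pseudodifferential operators of order 2 on $\TT$ with principal symbol $\sigma_P$. Time is only a parameter in this construction: lower order terms do not contribute to the limit, and G\aa rding's inequality makes the limit a positive functional of $\sigma_P$.

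We may also assume that $\ve^{-1}W(v)\,dx\,dt$ converges weakly to a measure $\omega_W$. Let $\omega$ be the sum of $\omega_W$ and the projection of $\frac12Q\mu$ to $[0,T]\times\TT$. We disintegrate $d\mu=d\mu_{t,x}(k)\,d\omega(t,x)$ and write
$$\la g\ra(t,x)=\int_{\Sp}g(t,x,k)\,d\mu_{t,x}(k),\qquad\text{so that}\quad\omega_W=\big(1-\tfrac12\la Q\ra\big)\omega .$$
Multiply the estimate of Theorem \ref{modica} by a smooth nonnegative function of $t$ and integrate. By \eqref{res} and \eqref{enbd} the right side is $O(\ve)$. So for each $p\in\mathbb Q^d$ we have $\la(p\cdot k)^2\ra\le2-\la Q\ra$ at $\omega$-almost every point of the open set where $(p\cdot k)^2<Q(x,k)$ on $\Sp$. By density of these vectors, at $\omega$-almost every $(t,x)$,
\begin{equation}\label{mod-lim}
\la Q+(p\cdot k)^2\ra\le2\quad\text{for all $p\in\RR^d$ such that }(p\cdot k)^2\le Q(x,k)\text{ on }\Sp .
\end{equation}

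\subsection{The Localized Energy}
Let $G=([0,T)\times\TT)\setminus(\{0\}\times\Gamma_0)$. Take $\zeta\in C_c^\infty(G)$ and a smooth vector field $X(t,x)$, and set
$$B=2\zeta X,\qquad P=\tfrac12[\cA,\zeta]+X\cdot\nabla,\qquad
E^\zeta=\frac\ve2(\cA(\zeta v)|\zeta v)+\frac1\ve\int_\TT\zeta^2W(v)\,dx .$$
Then $E^\zeta(T)=0$, and $E^\zeta(0)\to0$ by \eqref{adm}. With $f=\cA v+\ve^{-2}W'(v)=r_\ve-\partial_tv$ we compute
$$\frac d{dt}E^\zeta=\ve(\cA(\zeta v)|v\,\partial_t\zeta)+\frac1\ve\int_\TT\partial_t(\zeta^2)W(v)\,dx+\ve(\zeta\partial_tv|\zeta f+[\cA,\zeta]v).$$
The time integral of the first two terms tends to $\int\partial_t(\zeta^2)\,d\omega$. The third term equals
$$\ve(\zeta\partial_tv|2Pv-\zeta\partial_tv)+\ve(f|B\cdot\nabla v)+\ve(r_\ve|\zeta^2\partial_tv-B\cdot\nabla v).$$
Here the first summand is at most $\ve|Pv|_2^2$, and $P^*P$ has the principal symbol $(F\cdot\nabla\zeta-X\cdot k)^2$, where $F=F(x,k)$. The last summand tends to 0 in $L_1(0,T)$. For the second one, integration by parts gives
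$$(f|B\cdot\nabla v)=\tfrac12\big([\cA,B\cdot\nabla]v-(\dv B)\cA v\,\big|\,v\big)-\ve^{-2}\int_\TT W(v)\dv B\,dx .$$
We integrate over $(0,T)$ and apply \eqref{mdm}, with the result
\begin{equation}\label{brakke}
0\le\int\Big[\partial_t(\zeta^2)-\dv B+\big\la\tfrac12\{Q,B\cdot k\}+(F\cdot\nabla\zeta-X\cdot k)^2\big\ra\Big]d\omega .
\end{equation}
By approximation, \eqref{brakke} remains valid for all $\zeta\in C^1_c(G)$ and $X\in C^1$.

\section{Global Convergence}
We assume (C) in Subsections 5.1--5.3.

\subsection{The Support of the Energy}
Let $\Gamma=\supp\omega\cap\{t<T\}$. The idea of showing that such a set is a subsolution goes back, for isotropic flows, to Ilmanen \cite{Il93} and to Ambrosio and Soner \cite{AS97}. We shall need only \eqref{mod-lim} and \eqref{brakke}, and no rectifiability or equipartition of energy.

Let $\theta$ be smooth, and suppose that $\theta|_\Gamma$ has a local maximum at $(t_0,x_0)\in\Gamma\cap G$. We claim that at this point
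\begin{equation}\label{touch}
\text{(a)}\ \ \partial_t\theta\ge\cL\theta\ \text{ if }\nabla\theta\ne0,\qquad
\text{(b)}\ \ \partial_t\theta\ge0\ \text{ if }\nabla\theta=0,\ \nabla^2\theta=0 .
\end{equation}
Assume the contrary, and normalize $\theta(t_0,x_0)=0$. In case (a) we subtract $|t-t_0|^4+|x-x_0|^4$ from $\theta$. In case (b) we replace $\theta$ by
$$\partial_t\theta(t_0,x_0)(t-t_0)-C|t-t_0|^{3/2}-C|x-x_0|^3,$$
which for large $C$ is smaller than $\theta$ in a punctured neighborhood. In both cases the maximum is now strict. Put
$$q=\nabla\theta,\qquad Y=F(x,q),\qquad\lambda=\varphi(x,q),\qquad\xi=Y/\lambda,$$
with $\xi=0$ where $q=0$. Then $Y\cdot q=\lambda^2$, and $\theta$ and $Y$ are $C^1$ near $(t_0,x_0)$. In case (b), both $Y$ and $\nabla Y$ vanish at this point. Define
$$\cH=\partial_t\theta-\dv Y+\tfrac12\la\{Q,Y\cdot k\}\ra,\qquad\cG=\lambda^2-\la(F\cdot q)(Y\cdot k)\ra .$$

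By \eqref{CS} we may take $p=\xi$ in \eqref{mod-lim}. Hence $\varrho:=1-\frac12\la Q+(\xi\cdot k)^2\ra\ge0$ holds $\omega$-almost everywhere. We can write
\begin{equation}\label{G}
\cG=\lambda^2\varrho+\tfrac12\la\lambda^2Q-(F\cdot q)^2\ra+\tfrac12\la(F\cdot q-Y\cdot k)^2\ra,
\end{equation}
and all three terms are nonnegative, the second one by \eqref{CS}.

Next we show that
\begin{equation}\label{H}
\cH\le-c+C\cG\qquad\text{$\omega$-almost everywhere near }(t_0,x_0).
\end{equation}
In case (b) this follows from $\partial_t\theta<0$, $\la Q\ra\le2$, and the smallness of $Y$ and $\nabla Y$. In case (a) we have $\cH+c=\varrho(\partial_t\theta-\dv Y+c)+\la H\ra$, where
$$H=\tfrac12\big(Q+(\xi\cdot k)^2\big)(\partial_t\theta-\dv Y+c)+\tfrac12\{Q,Y\cdot k\}$$
is even and homogeneous of degree 2 in $k$. The nonnegative function $Q-(\xi\cdot k)^2$ of $(x,k)$ vanishes at $k=q$, and so does its gradient. Thus $\{Q,\xi\cdot k\}=\{Q-(\xi\cdot k)^2,\xi\cdot k\}=0$ at $k=q$. As $Y=\lambda\xi$, we obtain there $\frac12\{Q,Y\cdot k\}=\lambda^2\xi\cdot\nabla\lambda$, and therefore
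$$H|_{k=q}=\lambda^2(\partial_t\theta-\lambda\dv\xi+c)=\lambda^2(\partial_t\theta-\cL\theta+c).$$
This is negative at $(t_0,x_0)$ for small $c>0$. In all directions other than $\pm q$, inequality \eqref{CS} is strict. By compactness of $\Sp$, there is $C$ with $H<C(\lambda^2Q-(F\cdot q)^2)$ on $\Sp$ at $(t_0,x_0)$, and this persists nearby. In view of \eqref{G} and $\lambda>0$, estimate \eqref{H} follows.

For small $\gamma>0$ let $s=(\theta+\gamma)_+$. We insert $\zeta=s^3$ and $X=3s^2Y$ into \eqref{brakke}, after multiplying them by a fixed cut-off function which equals 1 near $(t_0,x_0)$. Since the maximum is strict, the cut-off does not affect the integrand on $\Gamma$ when $\gamma$ is small. Thus $B=6s^5Y$, and on $\Gamma$ we have $s\le\gamma$. By \eqref{G} and \eqref{H}, the integrand is
$$6s^5\cH-30s^4\cG+9s^4\la(F\cdot q-Y\cdot k)^2\ra\le6s^5\cH-12s^4\cG\le-6cs^5,$$
provided $C\gamma\le2$. But $s>0$ near the point $(t_0,x_0)$ of $\supp\omega$. This contradicts \eqref{brakke} and proves \eqref{touch}.

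\subsection{Identification of the Limit}
Taking $\theta=-t$ in \eqref{touch}, we see that $\Gamma$ contains no point $(0,x_0)$ with $x_0\notin\Gamma_0$. Taking $\theta=-\phi$, we see that the characteristic function $\chi_\Gamma$ is a subsolution of \eqref{LS}; at points outside $\Gamma$ the condition is trivial. Let $U$ be the solution of \eqref{LS}. The functions $1\pm\gamma U$ are solutions too, and for small $\gamma>0$ they dominate $\chi_\Gamma$ at $t=0$. By comparison, $\chi_\Gamma\le1-\gamma|U|$, that is,
\begin{equation}\label{incl}
\Gamma\subset\{U=0\}.
\end{equation}
By \eqref{enbd}, $\omega$ does not charge $\{t=T\}$. Hence $\int_0^T\int_\TT U^2e_\ve(v_\ve)\,dx\,dt\to0$.

It remains to determine the phases. Let $\psi(s)=\int_0^s|1-\sigma^2|\,d\sigma$. Then $\psi'=\sqrt{2W}$ and $|s_1-s_2|^2\le C|\psi(s_1)-\psi(s_2)|$. By \eqref{enbd} and the Cauchy-Schwarz inequality, $\psi(v_\ve)$ is bounded in $L_\infty((0,T);W^1_1)\cap C^{1/2}([0,T];L_1)$. So a subsequence of $v_\ve$ converges in $C([0,T];L_2)$ to a function $v_*$ with values $\pm1$. Outside $\Gamma$ we have $\ve^{-1}W(v_\ve)\to0$, hence $\nabla_{t,x}\psi(v_\ve)\to0$, locally in $L_1$. By \eqref{incl}, $v_*$ is constant on each component $O$ of $\{U>0\}$ in $[0,T)\times\TT$.

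Every such component meets $\{t=0\}$. Otherwise, for small $\gamma>0$, the function $U-\gamma/(T-t)$ would have a positive local maximum in $O$ at a positive time, which is impossible for a subsolution. Thus $v_*=1$ on $O$ by \eqref{adm}. In the same way $v_*=-1$ on $\{U<0\}$. Since every sequence $\ve\to0$ has a subsequence with these properties, we arrive at the main result.

\begin{thm}\label{main}
Let $d\ge2$, let $A_\ii,A_\ee$ be smooth, symmetric and positive definite on $\TT$, and assume {\rm(C)}. Let $U_0\in C(\TT)$, and let $U$ be the solution of the level set equation \eqref{LS}. Suppose $v_\ve$ solves \eqref{macro}, or more generally \eqref{res}, with initial values admissible for $U_0$ in the sense of \eqref{adm}. Then for each $T>0$, as $\ve\to0$,
$$\sup_{0\le t\le T}\int_\TT U^2\,|v_\ve-\sgn U|^2\,dx\to0,\qquad\int_0^T\!\!\int_\TT U^2e_\ve(v_\ve)\,dx\,dt\to0 .$$
\end{thm}
\noindent
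{\bf Remarks.} {\bf(i)} If $\{U=0\}$ is a null set, then $v_\ve\to\sgn U$ in $L_2((0,T)\times\TT)$. For any $U_0$, this applies to $U_0-c$ for all but countably many $c$. As in \cite{ESS92}, nothing is claimed inside a fattened zero set.\\[1mm]
{\bf(ii)} Uniform convexity is not needed, so the borderline tensors, for which \eqref{law} degenerates, are included.

\subsection{Unprepared Data}
Now let $v$ solve \eqref{macro} with an initial value $v_0\in C^\infty(\TT)$ which is independent of $\ve$ and has 0 as a regular value. We show that $v$ becomes admissible for $U_0=v_0$ after a short time. As in the scalar case \cite{Ch92}, the initial layer is described by the kinetic equation $\partial_tV=-\ve^{-2}W'(V)$, $V(0)=v_0$. Its solution is
$$V=\kappa v_0\big(1+(\kappa^2-1)v_0^2\big)^{-1/2},\qquad\kappa=e^{2t/\ve^2}.$$
Differentiation shows that
$$|1-V^2|+\kappa^{-1}|\nabla V|+\kappa^{-2}|\nabla^2V|\le C(1+\kappa|v_0|)^{-2}.$$
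The set $\{|v_0|<s\}$ has measure at most $Cs$. Hence
$$|\cA V|_2\le C\kappa^{3/2},\qquad|v_0\cA V|_2\le C|v_0V|_{H^2}+C|V|_{H^1}\le C\kappa^{1/2}.$$
The function $z=(v-V)/\kappa$ satisfies $z(0)=0$ and
$$\partial_tz+\cA z+2\ve^{-2}\kappa^{-1}(v^3-V^3)=-\kappa^{-1}\cA V .$$
We test with $z$ and with $v_0^2z$. Using $(v^3-V^3)(v-V)\ge\frac14(v-V)^4$, \eqref{shift}, and \eqref{gar} with $p=0$, we obtain
\begin{align*}
\frac d{dt}|z|_2^2+c\int_\TT\big(|\nabla z|^2+\ve^{-2}\kappa^2z^4\big)dx&\le C\kappa^{1/2}|z|_2,\\
\frac d{dt}|v_0z|_2^2+c\int_\TT v_0^2\big(|\nabla z|^2+\ve^{-2}\kappa^2z^4\big)dx&\le C\kappa^{-1/2}|z|_2+C|z|_2^2 .
\end{align*}
Let $T_\ve=\frac12\ve^2|\log\ve|$, so that $\kappa(T_\ve)=1/\ve$. The integrals of $\kappa^{1/2}$ and $\kappa^{-1/2}$ over $(0,T_\ve)$ are at most $\ve^{3/2}$ and $\ve^2$. Therefore $|z|_2\le C\ve^{3/2}$ on this interval, and the integrals of the two right hand sides are at most $C\ve^3$ and $C\ve^{7/2}$.

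On $[T_\ve-\ve^2,T_\ve]$, the factor $\kappa$ is comparable to $1/\ve$. Averaging over this interval, we find a time $t_\ve$ in it at which $w=v-V=\kappa z$ satisfies
$$\int_\TT\big(1+\ve^{-1/2}v_0^2\big)\big[\ve|\nabla w|^2+\ve^{-1}(w^2+w^4)\big]dx\le C .$$
The bounds on $V$ show that $V(t_\ve)$ is admissible for $v_0$. Since $V$ is bounded,
\begin{equation}\label{pert}
e_\ve(V+w)\le C\big[e_\ve(V)+\ve|\nabla w|^2+\ve^{-1}(w^2+w^4)\big],
\end{equation}
so $v(t_\ve)$ is admissible as well. We apply Theorem \ref{main} to $v(t_\ve+\cdot)$. The shift $t_\ve\to0$ is harmless, because $U^2|v-\sgn U|^2=(Uv-|U|)^2$ and $U$ is continuous. This gives

\begin{corollary}
Assume {\rm(C)}, and let $v_0\in C^\infty(\TT)$ have the regular value $0$. Let $v_\ve$ and $U$ solve \eqref{macro} and \eqref{LS}, both with initial value $v_0$. Then
$$\int_\TT U^2\,|v_\ve-\sgn U|^2\,dx\to0\quad\text{as }\ve\to0,$$
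locally uniformly in $t\in(0,\infty)$.
\end{corollary}

\subsection{Necessity of Convexity}
Let $A_\ii,A_\ee$ be constant, and suppose $\varphi$ is not convex. Then it is not convex on some plane spanned by $l_1,l_2\in\mathbb Z^d$. Considering functions of $(l_1\cdot x,l_2\cdot x)$ only, we may assume $d=2$.

Choose a rational direction $k_0$ at which $\nabla^2\varphi$ has a negative eigenvalue. For periodic graphs with normals close to $k_0$, the law \eqref{law} is backward uniformly parabolic. Solving it in reversed time from a small nonconstant graph, we get a smooth nonstationary solution on some interval $[0,T]$. Let $D(t)\subset\TT$ be the band between this curve and a fixed translate of it. Both boundary curves move by \eqref{law}.

The point $k_0/\varphi(k_0)$ is interior to the convex hull of the Frank diagram. So the ray through it leaves the hull in the interior of a segment $[k_1,k_2]$ with $\varphi(k_1)=\varphi(k_2)=1$. Writing the supporting line as $p\cdot k=1$, we have
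$$|p\cdot k|\le\varphi(k)\ \text{ on }\RR^2,\qquad p\cdot k_j=\varphi(k_j).$$
We take the graph so flat that its normals lie between $k_1$ and $k_2$. Let $\chi=\cos\vartheta$, with $\vartheta$ smooth, be equal to $\pm1$ near the component of $\partial D(0)$ whose inner normal is close to $\pm k_0$. In the spirit of the relative entropy of \cite{FLS20}, put
$$\cR(v)=E_\ve(v)-\int_\TT\chi\,p\cdot\nabla\psi(v)\,dx .$$
By Parseval's identity, $(\cA v|v)\ge|p\cdot\nabla v|_2^2$, and so $\cR(v)\ge\ve^{-1}\int_\TT(1-\chi^2)W(v)\,dx$. As $|\nabla\chi|^2\le C(1-\chi^2)$, solutions of \eqref{macro} satisfy
\begin{equation}\label{frozen}
\frac d{dt}\cR=-\ve|\partial_tv|_2^2+\int_\TT(p\cdot\nabla\chi)\sqrt{2W(v)}\,\partial_tv\,dx\le-\frac\ve2|\partial_tv|_2^2+C\cR .
\end{equation}

Consider a smooth set $D=\{\rho>0\}$ with $\varphi(\nabla\rho)=1$ on $\partial D=\{\rho=0\}$ and inner normal $\nu$, and let $v=\tanh(\rho/\ve)$. In \eqref{form} take $u_\ii=gv$ and $u_\ee=(g-1)v$, where $g$ is smooth and equals $q_\ee(\nu)/(q_\ii(\nu)+q_\ee(\nu))$ on $\partial D$. This gives
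$$\limsup_{\ve\to0}\cR(v)\le\frac43\int_{\partial D}\big(\varphi(\nu)-\chi\,p\cdot\nu\big)\,ds .$$
The right side is arbitrarily small if $\partial D$ is a fine zigzag approximation of $\partial D(0)$, with normals parallel to $k_1,k_2$ and slightly rounded corners. These zigzags have bounded length. A diagonal choice thus yields initial values with $\cR(v^0_\ve)\to0$ which are admissible for the signed distance to $\partial D(0)$. By \eqref{frozen} and Gronwall's inequality, $\ve\int_0^T|\partial_tv_\ve|_2^2\,dt\to0$. Hence $\psi(v_\ve(t))-\psi(v^0_\ve)\to0$ in $L_1$, and the front does not move at all.

\begin{thm}
Let $A_\ii,A_\ee$ be constant and violate {\rm(C)}. Then there are a smooth nonstationary solution $\partial D(t)$, $0\le t\le T$, of \eqref{law} and initial values, admissible for the signed distance to $\partial D(0)$, such that the solutions of \eqref{macro} satisfy
$$v_\ve(t)\to2\chi_{D(0)}-1\quad\text{in }L_2\text{ for all }t\in[0,T].$$
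\end{thm}

\section{The Microscopic Problem}
We return to \eqref{micro}, with $d=3$ and $1/\eta\in\mathbb N$. Let a smooth closed surface divide the unit torus into $Y_\ii$ and $Y_\ee$, and assume that the periodic extensions of both sets are connected. The sets $\Omega^\eta_j$ are obtained from these by scaling with $\eta$. Let ${\sf a}$ be symmetric, positive definite, and smooth on each $\overline Y_{\!j}$. The homogenized tensors are constant and positive definite. They are defined by
\begin{equation}\label{hom}
k\cdot A_jk=\min_{\chi}\int_{Y_j}{\sf a}(k+\nabla\chi)\cdot(k+\nabla\chi)\,dy,
\end{equation}
and the periodic minimizer is written as $\chi_j\cdot k$. Let $m_\eta$ be the surface measure on $\Sigma_\eta$, normalized to total mass 1. The weak form of \eqref{micro} is
\begin{equation}\label{weak}
\int\big(\partial_tv+\ve^{-2}W'(v)\big)(\phi_\ii-\phi_\ee)\,dm_\eta+\sum_j\int_{\Omega_j^\eta}{\sf a}(x/\eta)\nabla u_j\cdot\nabla\phi_j\,dx=0
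\end{equation}
for $\phi_j\in H^1(\Omega^\eta_j)$. We take the initial value $v^0=\tanh(U_0/\ve)$ on $\Sigma_\eta$, where $U_0$ is smooth with regular value 0. A unique global strong solution exists by \cite{CS02,SP18}.

A direct comparison with \eqref{macro} by Gronwall's inequality would lose a factor $e^{CT/\ve^2}$. We show instead that a local average of $v$ satisfies \eqref{res}.

We use three standard facts from periodic homogenization. First, by \cite{ACDP92}, functions on $\Omega^\eta_j$ have linear extensions $\tilde u_j\in H^1(\TT)$ with $|\nabla\tilde u_j|_2\le C|\nabla u_j|_{L_2(\Omega_j^\eta)}$. Second, the trace and Poincar\'e inequalities on each period cell give
\begin{equation}\label{avg}
\Big|\int g\,dm_\eta-\int_\TT g\,dx\Big|\le C\eta|\nabla g|_1 .
\end{equation}
Third, for $\phi\in H^2$, $u\in H^1$ and $\phi^\eta=\phi+\eta\chi_j(x/\eta)\cdot\nabla\phi$,
\begin{equation}\label{corr}
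\Big|\int_{\Omega_j^\eta}{\sf a}(x/\eta)\nabla\phi^\eta\cdot\nabla u\,dx-\int_\TT A_j\nabla\phi\cdot\nabla u\,dx\Big|\le C\eta|\phi|_{H^2}|\nabla u|_2 .
\end{equation}
To see this, extend the flux ${\sf a}(k+\nabla(\chi_j\cdot k))$ by zero outside $Y_j$ and subtract its mean $A_jk$. The result is bounded and divergence free, hence it is the divergence of a bounded periodic skew-symmetric matrix. One integration by parts gives \eqref{corr}; cf.\ \cite{JKO94}.

Assume $\eta\le\ve^2$. Then $\ve^{-1}\int W(v^0)\,dm_\eta\le C$ by \eqref{avg}, and the pair $(v^0,0)$ shows that the initial Dirichlet energy is at most $C/\ve$. The energy identity for \eqref{micro} and \eqref{avg} now imply, for the extension $\tilde v=\tilde u_\ii-\tilde u_\ee$ of $v$,
\begin{equation}\label{micro-en}
\sup_t\Big(\ve|\tilde v|_{H^1}^2+\frac1\ve\int W(v)\,dm_\eta\Big)+\ve\int_0^T\!\!\int|\partial_tv|^2\,dm_\eta\,dt\le C .
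\end{equation}
In what follows, $\lesssim$ means an inequality up to a factor $C\ve^{-M}$ with an absolute exponent $M$, and $L_r(E)$ stands for $L_r((0,T);E)$.

Given $\phi\in H^3\hookrightarrow C^1$, let $\phi=\phi_\ii-\phi_\ee$ be a minimizing decomposition in \eqref{form}, with $|\phi_j|_{H^3}\le C|\phi|_{H^3}$. Then $\sum_j(A_j\nabla\phi_j|\nabla\tilde u_j)=(\cA\phi|\tilde v)$. We use $\phi_\ii^\eta,\phi^\eta_\ee$ in \eqref{weak}. Their difference on $\Sigma_\eta$ is $\phi+O(\eta|\phi|_{H^3})$. By \eqref{corr}, and by \eqref{avg} for $g=W'(\tilde v)\phi$ and $g=\tilde v\phi$, we obtain
\begin{equation}\label{cons}
\begin{gathered}
{\sf R}:=\partial_t(vm_\eta)+\cA\tilde v+\ve^{-2}W'(\tilde v),\\
|{\sf R}|_{L_2(H^{-3})}+|vm_\eta-\tilde v|_{L_\infty(H^{-3})}\lesssim\eta .
\end{gathered}
\end{equation}

Let $\Pi_\ell$ be the Fourier projection onto frequencies $|k|\le\ell$, which commutes with $\cA$. Set
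$$L=\eta^{-1/3},\qquad\ell=\eta^{-1/8},\qquad z=\Pi_L\tilde v,\qquad\bar v=\Pi_\ell(vm_\eta).$$
For $\phi=\Pi_L\phi$, estimate \eqref{avg} gives $\int\phi^2\,dm_\eta\le C|\phi|_2^2$. By duality, $|\Pi_L(gm_\eta)|_2\le C|g|_{L_2(m_\eta)}$. We apply $\Pi_L$ to the definition of ${\sf R}$ and use \eqref{micro-en}, $H^1\hookrightarrow L_6$ and $L^3\eta=1$. This bounds $\cA z$, and together with \eqref{cons} it yields
$$|z|_{L_2(H^2)}\lesssim1,\qquad|\bar v-\Pi_\ell z|_{L_\infty(H^2)}\lesssim\ell^5\eta=\eta^{3/8}.$$
The residual $r=\partial_t\bar v+\cA\bar v+\ve^{-2}W'(\bar v)$ can be written as
\begin{align*}
r={}&\Pi_\ell{\sf R}+\cA(\bar v-\Pi_\ell z)\\
&+\ve^{-2}\big[W'(\bar v)-W'(z)+(1-\Pi_\ell)W'(z)+\Pi_\ell(W'(z)-W'(\tilde v))\big].
\end{align*}
The first two terms are $\lesssim\eta^{3/8}$ in $L_2(L_2)$. For the others, H\"older's inequality and $H^1\hookrightarrow L_6$ give
\begin{align*}
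|W'(\bar v)-W'(z)|_2&\lesssim|\bar v-z|_{H^1}\lesssim\eta^{3/8}+\ell^{-1}|z|_{H^2},\\
|(1-\Pi_\ell)W'(z)|_2&\le C\ell^{-1}|\nabla W'(z)|_2\lesssim\ell^{-1}|z|_{H^2},\\
|\Pi_\ell(W'(z)-W'(\tilde v))|_2&\le C\ell^{3/2}|W'(z)-W'(\tilde v)|_1\lesssim\ell^{3/2}L^{-1}=\eta^{7/48}.
\end{align*}
Using also $|v^0|_{H^2}\lesssim1$ and \eqref{avg} at $t=0$, we conclude that
$$|r|_{L_2(L_2)}+\sup_t|\bar v-\tilde v|_2+|\bar v(0)-v^0|_{H^1}\lesssim\eta^{1/8}.$$

If $\eta\le\ve^N$ with a sufficiently large absolute $N$, the left side is $O(\ve)$. Then $\bar v$ satisfies \eqref{res}, and $\bar v(0)$ is admissible by \eqref{pert}. Under (C), Theorem \ref{main} shows that $U\tilde v-|U|\to0$ in $L_2$, uniformly on $[0,T]$. Finally, approximate $U$ uniformly by a Lipschitz function $U'$ and apply \eqref{avg} to $(U'\tilde v-|U'|)^2$. For fixed $U'$ the error is $O(\eta/\ve)$. As $v$ is bounded in $L_2(m_\eta)$ and $\tilde v$ in $L_2$, the convergence carries over to the membrane.

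\begin{thm}
There is an absolute exponent $N$ with the following property. Let $d=3$, let the cell geometry and ${\sf a}$ be as above, and assume that the tensors \eqref{hom} satisfy {\rm(C)}. Let $U_0\in C^\infty(\TT)$ have the regular value $0$, let $U$ solve \eqref{LS}, and let $v_{\ve,\eta}$ solve \eqref{micro} with initial value $\tanh(U_0/\ve)$. Then for each $T>0$
$$\sup_{0\le t\le T}\frac1{|\Sigma_\eta|}\int_{\Sigma_\eta}U^2\,|v_{\ve,\eta}-\sgn U|^2\,d\Sigma_\eta\to0\qquad\text{as }\ve\to0,\ \eta\le\ve^N .$$
\end{thm}

The cubic form of the ionic current enters in an essential way through Theorem \ref{line}. Other currents, insulated boundaries, and the driving force which an unbalanced threshold or a gating variable adds to \eqref{law} are not covered by these results.

\begin{thebibliography}{99}
\bibitem{ACDP92} E.~Acerbi, V.~Chiad\`o Piat, G.~Dal Maso, D.~Percivale, An extension theorem from connected sets, and homogenization in general periodic domains. {\em Nonlinear Anal.} {\bf18} (1992).
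\bibitem{ACS00} L.~Ambrosio, P.~Colli Franzone, G.~Savar\'e, On the asymptotic behaviour of anisotropic energies arising in the cardiac bidomain model. {\em Interfaces Free Bound.} {\bf2} (2000).
\bibitem{AS97} L.~Ambrosio, H.M.~Soner, A measure theoretic approach to higher codimension mean curvature flows. {\em Ann. Scuola Norm. Sup. Pisa} {\bf25} (1997).
\bibitem{BG95} G.~Barles, C.~Georgelin, A simple proof of convergence for an approximation scheme for computing motions by mean curvature. {\em SIAM J. Numer. Anal.} {\bf32} (1995).
\bibitem{BSS93} G.~Barles, H.M.~Soner, P.E.~Souganidis, Front propagation and phase field theory. {\em SIAM J. Control Optim.} {\bf31} (1993).
\bibitem{BCP97} G.~Bellettini, P.~Colli Franzone, M.~Paolini, Convergence of front propagation for anisotropic bistable reaction-diffusion equations. {\em Asymptot. Anal.} {\bf15} (1997).
\bibitem{BPP13} G.~Bellettini, M.~Paolini, F.~Pasquarelli, Nonconvex mean curvature flow as a formal singular limit of the nonlinear bidomain model. {\em Adv. Differential Equations} {\bf18} (2013).
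\bibitem{Ch92} X.~Chen, Generation and propagation of interfaces for reaction-diffusion equations. {\em J. Differential Equations} {\bf96} (1992).
\bibitem{CGR90} P.~Colli Franzone, L.~Guerri, S.~Rovida, Wavefront propagation in an activation model of the anisotropic cardiac tissue: asymptotic analysis and numerical simulations. {\em J. Math. Biol.} {\bf28} (1990).
\bibitem{CPS14} P.~Colli Franzone, L.F.~Pavarino, S.~Scacchi, {\em Mathematical Cardiac Electrophysiology}. Springer, 2014.
\bibitem{CS02} P.~Colli Franzone, G.~Savar\'e, Degenerate evolution systems modeling the cardiac electric field at micro- and macroscopic level. In: {\em Evolution Equations, Semigroups and Functional Analysis}, Birkh\"auser, 2002.
\bibitem{ESS92} L.C.~Evans, H.M.~Soner, P.E.~Souganidis, Phase transitions and generalized motion by mean curvature. {\em Comm. Pure Appl. Math.} {\bf45} (1992).
\bibitem{FLS20} J.~Fischer, T.~Laux, T.M.~Simon, Convergence rates of the Allen-Cahn equation to mean curvature flow: a short proof based on relative entropies. {\em SIAM J. Math. Anal.} {\bf52} (2020).
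\bibitem{Ge91} P.~G\'erard, Microlocal defect measures. {\em Comm. Partial Differential Equations} {\bf16} (1991).
\bibitem{Gi06} Y.~Giga, {\em Surface Evolution Equations. A Level Set Approach}. Birkh\"auser, 2006.
\bibitem{GGIS91} Y.~Giga, S.~Goto, H.~Ishii, M.-H.~Sato, Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains. {\em Indiana Univ. Math. J.} {\bf40} (1991).
\bibitem{Il93} T.~Ilmanen, Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature. {\em J. Differential Geom.} {\bf38} (1993).
\bibitem{JKO94} V.V.~Jikov, S.M.~Kozlov, O.A.~Oleinik, {\em Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.
\bibitem{Ke91} J.P.~Keener, An eikonal-curvature equation for action potential propagation in myocardium. {\em J. Math. Biol.} {\bf29} (1991).
\bibitem{MMNS22} H.~Matano, Y.~Mori, M.~Nara, K.~Sakakibara, Asymptotic behavior of fronts and pulses of the bidomain model. arXiv:2105.00169.
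\bibitem{Mo85} L.~Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations. {\em Comm. Pure Appl. Math.} {\bf38} (1985).
\bibitem{MM16} Y.~Mori, H.~Matano, Stability of front solutions of the bidomain equation. {\em Comm. Pure Appl. Math.} {\bf69} (2016).
\bibitem{PSC05} M.~Pennacchio, G.~Savar\'e, P.~Colli Franzone, Multiscale modeling for the bioelectric activity of the heart. {\em SIAM J. Math. Anal.} {\bf37} (2005).
\bibitem{SP18} G.~Simonett, J.~Pr\"uss, On the microscopic bidomain problem with FitzHugh-Nagumo ionic transport. arXiv preprint, 2018.
\bibitem{So97} H.M.~Soner, Ginzburg-Landau equation and motion by mean curvature, I and II. {\em J. Geom. Anal.} {\bf7} (1997).
\bibitem{Ta90} L.~Tartar, $H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf115} (1990).
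\end{thebibliography}

\end{document}
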